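\documentclass{amsart}
\usepackage{amssymb}

\def\tr{\mathop{\mathrm{tr}}\nolimits}
\def\re{\mathop{\mathrm{Re}}\nolimits}
\def\diag{\mathop{\mathrm{diag}}\nolimits}
\def\rd{\mathrm{d}}
\def\ri{\mathrm{i}}
\def\TF{\mathrm{TF}}
\def\EE{\mathbb{E}}
\def\LL{\mathbb{L}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\sS{\mathsf{S}}
\def\sT{\mathsf{T}}
\def\sW{\mathsf{W}}
\def\sZ{\mathsf{Z}}
\def\gk{\mathfrak{k}}
\def\gt{\mathfrak{t}}
\def\gw{\mathfrak{w}}
\def\jx{\langle x\rangle}
\def\cm#1{|\!|\!|#1|\!|\!|}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nz}{\mathbb{N}}
\newcommand{\rz}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
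\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Scott Correction in QED]{The Energy of Heavy Atoms According to Quantum Electrodynamics: The Scott Correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a nucleus of charge $Z$ in quantum electrodynamics, with dynamical electrons, positrons, and photons and a gauge invariant ultraviolet regularization. No projection onto positive energies is made. The volume tends to infinity first, and then $Z\to\infty$ with $Z\alpha<1$ fixed. We show that the energy of the neutral atom, less that of the bare nucleus and the physical masses of the electrons, is the Thomas-Fermi energy plus a Scott correction of order $Z^2$. When the regularization is removed, the coefficient of this correction tends to the value predicted by Schwinger. The main tools are a splitting into electrons and positrons which is valid in every Euclidean field, and the log-concavity of the interacting vacuum measure.
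\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

The ground state energy of a neutral atom of large atomic number $Z$ is given to leading order by Thomas-Fermi theory, as Lieb and Simon \cite{LS} proved. The next term, $Z^2/2$ in atomic units, was predicted by Scott \cite{Sc} and established by Hughes \cite{Hu} and by Siedentop and Weikard \cite{SW1,SW2}. Fefferman and Seco \cite{FS} obtained the third. Scott's term is produced by the innermost electrons, whose velocity is $\kappa=Z\alpha$ times that of light, with $\alpha$ the fine structure constant. Its coefficient should therefore depend on $\kappa$. Schwinger \cite{Sw} predicted this dependence from Sommerfeld's fine structure formula.

The relativistic coefficient has since been determined in several models, and it depends on the model. The Chandrasekhar operator was treated in \cite{FSW1,SSS}. Frank, Siedentop, and Warzel \cite{FSW2} treated the operator of Brown and Ravenhall \cite{BR}, which confines the electrons to the positive subspace of the free Dirac operator. Handrek and Siedentop \cite{HS} used the Coulomb-Dirac operator for this purpose and found Schwinger's value; see \cite{MS} for other projections. Fournais, Lewin, and Triay \cite{FLT} found the same value in reduced Dirac-Fock theory.

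All these models are meant to approximate quantum electrodynamics (QED), and all of them discard the photons and freeze the Dirac sea. The discarded effects are not small on the scale in question. The self-energies of the $Z$ electrons add up to a term of order $Z^2$. So does the polarization of the vacuum around the nucleus. The interaction energy of the vacuum is even proportional to the volume.

Partial results are known. Without pair creation, the radiation field was included to leading order in \cite{ES}, and as a classical field to the order of the Scott correction in \cite{EFS}; see \cite{LL} for stability. Without photons, atoms in a polarized Dirac sea were constructed in the Hartree-Fock approximation in \cite{HLS}. With pairs and photons, ground states exist at weak coupling if the interaction is cut off in space \cite{BDG}. We know of no asymptotic formula for the energy of an atom in the presence of both. Such a formula is the subject of this paper.

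\subsection{The Hamiltonian}
We use units with $\hbar=c=1$ and put $e=\sqrt\alpha$. Fix a photon cutoff $\Lambda>0$, a lattice spacing $0<a<\min\{1/2,1/\Lambda\}$, and a side length $L\in a\nz$. Let $f$ be the Fourier transform, normalized by $f(0)=1$, of a radial Schwartz probability density, and assume that $f$ is supported in the unit ball. With sums over $k\in(2\pi/L)\zz^3$, $0<|k|<\Lambda$, and over two transverse polarizations, put
\begin{gather*}
A^\perp(x)=\sum_{k,\sigma}\Big(\frac{2\pi}{|k|L^3}\Big)^{1/2}f(k/\Lambda)\,\epsilon_{k\sigma}\big(b_{k\sigma}e^{\ri kx}+b_{k\sigma}^*e^{-\ri kx}\big),\qquad H_f=\sum_{k,\sigma}|k|\,b^*_{k\sigma}b_{k\sigma},\\
v_L(x)=\frac{4\pi}{L^3}\sum_k\frac{f(k/\Lambda)^2}{k^2}e^{\ri kx}.
\end{gather*}
As $L\to\infty$, $v_L$ tends to a smeared Coulomb potential $v$ with $0<v(x)\le1/|x|$.

The fermions live on the lattice $\LL=(a\zz/L\zz)^3$. Given a vector potential, let $A_j(x)$ be its integral along the bond from $x$ to $x+a\hat\jmath$, and let $(\sS_ju)(x)=e^{\ri eA_j(x)}u(x+a\hat\jmath)$. Wilson's Dirac operator \cite{Wi} on $\ell^2(\LL,\cz^4)$ is
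\begin{equation}\label{eq:dirac}
D_A=\sum_{j=1}^3\alpha_j\frac{\sS_j-\sS_j^*}{2\ri a}+\beta M_A,\qquad M_A=m+\frac1{2a}\sum_{j=1}^3(1-\sS_j)^*(1-\sS_j),
\end{equation}
with the standard Dirac matrices. We choose $m=1/(1-a)$. Then the free operator $D$ has the eigenvalues $\pm E(p)$ with $E(p)=m+p^2/2+O(p^4)$, so that the kinetic mass is one.

The Coulomb gauge Hamiltonian with a nucleus of charge $Z$ at the origin is
\begin{equation}\label{eq:H}
H_Z=\rd\Gamma(D_{A^\perp})+\alpha\,\cD_L(n-Z\mathbf 1_0)+H_f,\qquad \cD_L(\rho)=\tfrac12\sum_{x,y}\rho(x)v_L(x-y)\rho(y).
\end{equation}
It acts on the tensor product of the photon Fock space and the fermionic Fock space over $\ell^2(\LL,\cz^4)$. Here $n(x)$ is the number of fermions at $x$. A filled Dirac sea consists of $2|\LL|$ fermions. We denote by $E_L(N,Z)$ the ground state energy in the sector of $2|\LL|+N$ fermions. In this sector the electrons outnumber the positrons by $N$, and the numbers of pairs and photons are arbitrary.

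\subsection{Main result}
The physical mass of the electron is $E_L(1,0)-E_L(0,0)$. The binding energy of the neutral atom is therefore
\[
\cE_L(Z):=E_L(Z,Z)-E_L(0,Z)-Z\big(E_L(1,0)-E_L(0,0)\big).
\]
In atomic units it equals $\alpha^{-2}\cE_L(Z)$. Let $E_\TF(Z)=E_\TF(1)Z^{7/3}$ be the Thomas-Fermi energy in atomic units.

We write $\lambda_n(\cdot)$ for the negative eigenvalues of an operator, in increasing order and with multiplicities. Let $S_\kappa=p^2/2-\kappa/|x|$ act on two-spinors. Let $m+\lambda_n^{a,\Lambda}$ be the eigenvalues in $(0,m)$ of $D-\kappa v$ on the infinite lattice, and let $1+\lambda_n^D$ be those of the Coulomb-Dirac operator of mass one. Following \cite{FSW2} we introduce the spectral shifts
\begin{equation}\label{eq:shift}
s_{a,\Lambda}(\kappa)=\kappa^{-2}\sum_n\big(\lambda_n(S_\kappa)-\lambda_n^{a,\Lambda}\big),\qquad s^D(\kappa)=\kappa^{-2}\sum_n\big(\lambda_n(S_\kappa)-\lambda_n^D\big).
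\end{equation}

\begin{theorem}[\textbf{Scott correction in QED}]\label{t1}
Let $0<\kappa<1$ and $\Lambda>0$, and let $a$ be sufficiently small. Then the series $s_{a,\Lambda}(\kappa)$ converges absolutely and, with $\alpha=\kappa/Z$,
\[
\lim_{Z\to\infty}\ \limsup_{L\to\infty}\ Z^{-2}\Big|\alpha^{-2}\cE_L(Z)-E_\TF(Z)-\big(\tfrac12-s_{a,\Lambda}(\kappa)\big)Z^2\Big|=0 .
\]
\end{theorem}

\begin{theorem}[\textbf{Removal of the cutoffs}]\label{t2}
For $0<\kappa<1$ one has
\[
\lim_{\Lambda\to\infty}\lim_{a\to0}s_{a,\Lambda}(\kappa)=s^D(\kappa).
\]
\end{theorem}

Thus QED selects the coefficient $\frac12-s^D(\kappa)$ of Schwinger, in the whole range $\kappa<1$. At order $Z^2$, photons and pairs only change the masses of the electrons and of the nucleus.

The order of the limits is part of the statement. The volume is infinite from the outset. The ultraviolet cutoffs may be arbitrarily high, but they are fixed while $Z\to\infty$. We do not construct QED without cutoffs, and we give no rate of convergence.

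\subsection{Outline of the paper}
The difficulty is to cancel the extensive energy of an unknown interacting vacuum up to an error which does not depend on the volume. We do this in imaginary time, where the fermions move independently in a random field.

In Section~\ref{sec:sea} we show that in every such field the one-particle space splits into electrons and positrons, and that the sea contributes a positive weight. The cancellation then consists in normalizing this weight. The resulting probability measure is log-concave. Section~\ref{sec:shift} treats the static mean-field problem. The proof of Theorem~\ref{t1} is in Section~\ref{sec:proof}. The lower bound estimates a sum of Lyapunov exponents, and the upper bound evaluates a correlation function at a finite time. Appendix~\ref{app} contains the proof of Theorem~\ref{t2}.

Several ingredients are borrowed. A bound on the Euclidean Dirac propagator which is uniform in the field, together with the positivity of the determinant, was exploited by Vafa and Witten \cite{VW}. The use of indefinite quadratic forms for exponential dichotomies is classical \cite{DK}. The corrector in Subsection~\ref{sec:mass} is modeled on those of homogenization theory. The comparison with the Schr\"odinger atom, channel by channel, is that of \cite{FSW1,FSW2}.

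\section{The Dirac sea in a fluctuating field}\label{sec:sea}

Constants $C,c>0$ may depend on $\kappa,a,\Lambda$, but not on $\alpha$, $L$, or the inverse temperature $\tau$. Limits are taken in the order $\tau\to\infty$, $L\to\infty$, $\alpha\to0$, and $o(1)$ refers to this order.

We write $\partial_j$ for forward differences, $\jx=(1+|x|^2)^{1/2}$, $\re K=(K+K^*)/2$, and $\rho_\gamma$ for the density of $\gamma$. The action of a one-particle operator $K$ on Fock space is $\wedge K$. Block matrices refer to upper and lower components, $\iota$ embeds the upper ones, and $\Gamma_0=\diag(0,1)$. The free operator is $D=F\beta E(p)F^*$ with the Foldy-Wouthuysen multiplier $F$. On the Brillouin zone, $E(p)-m\ge cp^2$.

\subsection{Euclidean representation}
For any real function $\rho_0$ on $\LL$ we have
\begin{equation}\label{eq:square}
H_Z=\rd\Gamma(D_{A^\perp}-V)+\alpha\cD_L(n-\rho_0)+H_f+C_0,
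\end{equation}
where
\[
V=\kappa v_L-U,\qquad U=\alpha v_L*\rho_0,\qquad C_0=\tfrac12\alpha Z^2v_L(0)-\alpha\cD_L(\rho_0).
\]
Note that $\sum_xV(x)=0$.

From now on $A^\perp$ is the $\tau$-periodic Gaussian process associated with $H_f$. Let $\xi$ be an independent white noise with covariance $v_L(x-y)\delta(t-s)$, and let $\varphi$ be the periodic solution of $\dot\varphi+\varphi=\xi$. We put $A_0=\varphi$ and let $A_j$ be the bond integrals of $A^\perp-\nabla\varphi$. Then $A=(A_0,\dots,A_3)$ is a continuous Gaussian field. Its expectation is denoted by $\EE_0$.

Let $H(t)=D_{A(t)}+\ri eA_0(t)$. Let $\cU_V(t,s)$ be the propagator of $\dot u=-(H-V)u$, and let
\[
\cU_V^C(t,s)=e^{-\ri eA_0(t)}\cU_V(t,s)e^{\ri eA_0(s)}
\]
be its Coulomb gauge version. With $\tr_N$ the trace over the sector $N$,
\begin{equation}\label{eq:FK}
\frac{\tr_Ne^{-\tau H_Z}}{\tr e^{-\tau H_f}}=e^{-\tau C_0}\,\EE_0\Big[e^{\ri e\int_0^\tau(\rho_0,\xi)\rd t}\ \tr_N\wedge\,\cU^C_V(\tau,0)\Big].
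\end{equation}
To verify this, expand both sides in the off-diagonal part of $D_A$. In each term the occupation numbers $n(x,t)$ are piecewise constant. The factors containing $\varphi$ combine to $\exp(-\ri e\int(n-\rho_0,\xi)\rd t)$, whose expectation is $\exp(-\alpha\int\cD_L(n-\rho_0)\rd t)$. What remains is the Feynman-Kac formula for $H_f$. The same argument allows fermionic operators to be inserted at fixed times, and $Z$ and $\rho_0$ to jump at these times.

Let $\cm\cdot$ be the Cameron-Martin norm of $A$. Its square dominates a multiple of $\int(|\dot A^\perp|^2+|\nabla A^\perp|^2+|\nabla\dot\varphi|^2+|\nabla\varphi|^2)$. For a field $B$ on $\LL$ let $\mathsf F_B=(\dot B_j-\partial_jB_0,\ \partial_iB_j-\partial_jB_i)$ be its field strength, and put
\[
\|B\|_*^2=\int_0^\tau\big(\|\mathsf F_B\|_2^2+L^{-2}\|B\|_2^2\big)\rd t .
\]
The fields are band-limited and have no zero mode. Hence the inequalities of Poincar\'e and Sobolev, and the trace theorem in time, give for $\tau\ge L$
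\begin{multline}\label{eq:sob}
\|B\|_*^2+\int_0^\tau\big(\|B\|_6^2+\|\partial B_0\|_2^2\big)\rd t\\+\sup_t\Big(\|B\|_6^2+\|\partial B_0\|_3^2+\sum_{j=1}^3\|B_j\|_3^2\Big)\le C\cm B^2 .
\end{multline}

\subsection{Electrons and positrons}
For a positive function $g$ we write $K=O(g)$ if $|K(x,y)|\le C_r\,g(x)\langle x-y\rangle^{-r}$ for every $r$. All our $g$ satisfy $g(x)\le C\langle x-y\rangle^Cg(y)$, so that weights can be moved through such operators by Schur's test. Put
\[
[B](x,t)=\sum_y\langle x-y\rangle^{-10}\Big(|B(y,t)|+\int_\rz\langle t-s\rangle^{-10}|B(y,s)|\,\rd s\Big).
\]
We call an operator-valued function $K(A,t)$ \emph{local} if its $n$-th derivative in the direction $B$ is $O(e^n[B]^n)$ for $n\le3$, uniformly in $A$. Its Taylor expansion at $A=0$ is written $K_0+eK_1+e^2K_2+\dots$.

\begin{lemma}[\textbf{Splitting}]\label{l:split}
For every bounded $\tau$-periodic field $A$ on $\LL$ there is a periodic invertible $\Phi(t)=(\Phi_+,\Phi_-)$ with
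\[
\Phi^{-1}(\partial_t+H)\Phi=\partial_t+\diag(h_+,h_-)
\]
and with the following properties.
\begin{enumerate}
\item $\Phi$, $\Phi^{-1}$, $Q=\Phi\Gamma_0\Phi^{-1}$, and $P=1-Q$ are local. For $A=0$ one has $h_\pm=\pm E(p)$ and $\Phi=Fs$, where $s=(E/M_0)^{1/2}$.
\item $\re h_\pm$ are local, $\re h_-\le-m$, and $\re h_+=m+\sZ^*\sZ$. Here $\sZ$ is local and does not change if a function of $t$ alone is added to $A_0$.
\item $h_\pm$ is local up to terms linear in $eA_0(\cdot,t)$ with local coefficients. Moreover $h_\pm-\ri eA_0=O(1+e[\partial A_0])$.
\item $\re\tr_{\cz^4}Q(x,x)=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
After multiplication by $\beta$, all terms of $\partial_t+H$ except the mass term are antisymmetric. Hence
\begin{equation}\label{eq:krein}
\re\beta(\partial_t+H)=M_A\ge m,\qquad \frac{\rd}{\rd t}(u,\beta u)=-2(u,M_Au)\quad\text{if }\dot u=-Hu .
\end{equation}
So $\|(\partial_t+H)^{-1}\|\le1/m$ on $L^2(\rz,\ell^2)$. The bound $2/m$ persists after conjugation with the exponential of any function of $(x,t)$ with a small Lipschitz constant.

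In particular, $\cU_0(t+\tau,t)$ has no eigenvalue of modulus one. Let $P(t)$ and $Q(t)$ be its spectral projections for the inside and the outside of the unit circle. The kernel of $(\partial_t+H)^{-1}$ is $\cU_0(t,s)P(s)$ for $t>s$ and $-\cU_0(t,s)Q(s)$ for $t<s$. Since $A_0$ only contributes phases to the Dyson series,
\begin{equation}\label{eq:speed}
|\cU_0(t,s)(x,y)|\le e^{C|t-s|-|x-y|}.
\end{equation}
Used for $|t-s|\le1$, this turns the weighted $L^2$ bound into the pointwise bound $Ce^{-c|t-s|-c|x-y|}$ on the kernel of $(\partial_t+H)^{-1}$. By the resolvent formula, $P$ and $Q$ are local, even with exponential weights.

Integrating \eqref{eq:krein} to $t=\pm\infty$ gives $(u,\beta u)\ge c\|u\|^2$ on the range of $P$ and $(u,\beta u)\le-c\|u\|^2$ on that of $Q$. Both ranges therefore have dimension $2|\LL|$. If $u$ has only upper components, then $((u-Pu),\beta(u-Pu))\le0$ implies $\|Pu\|\ge\|u\|/2$. Thus
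\[
\Phi_+=P\iota\,(\iota^*P^*\beta P\iota)^{-1/2}
\]
is well defined, and it is local by the Combes-Thomas estimate. Define $\Phi_-$ likewise with $Q$, $-\beta$, and the lower components. The rows of $\Phi^{-1}$ are $\hat\Phi_+=\Phi_+^*\beta P$ and $\hat\Phi_-=-\Phi_-^*\beta Q$. This proves (1).

Since $\Phi_\pm^*\beta\Phi_\pm=\pm1$, \eqref{eq:krein} gives $\re h_\pm=\pm\Phi_\pm^*M_A\Phi_\pm$. This is (2), where $\sZ$ has the components $\sqrt{2m}\,\Gamma_0\Phi_+$ and $(1-\sS_j)\Phi_+/\sqrt{2a}$. Assertion (3) follows from $\dot P=-[D_A,P]-\ri e[A_0,P]$.

Finally, let $\alpha_5$ be a Hermitian unitary matrix which anticommutes with $\beta$ and all $\alpha_j$. Then $\alpha_5H\alpha_5=-H^*$, whence
\begin{equation}\label{eq:five}
\alpha_5P\alpha_5=Q^*.
\end{equation}
Taking the trace on the diagonal gives (4).
\end{proof}

\subsection{The vacuum measure}
Let $\cU_\pm$ be the propagators of $\dot u=-h_\pm u$. By Lemma~\ref{l:split}, $\cU_+(\tau,0)$ and $\cU_-(\tau,0)^{-1}$ have norm at most $e^{-m\tau}$. Put
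\[
S(A)=\int_0^\tau\Big(\tr h_--2\ri e\sum_xA_0\Big)\rd t .
\]
The second term vanishes for our Gaussian field. Hence, uniformly in $A$ and with constants depending on $L$,
\begin{equation}\label{eq:sectors}
\begin{split}
\tr_0\wedge\,\cU_0(\tau,0)&=e^{-S}\big(1+O(e^{-2m\tau})\big),\\
\tr_1\wedge\,\cU_0(\tau,0)&=e^{-S}\big(\tr\cU_+(\tau,0)+O(e^{-3m\tau})\big).
\end{split}
\end{equation}

\begin{lemma}[\textbf{Effective action}]\label{l:action}
$S$ is real, bounded, and even. For $\tau\ge L$ and all $A$,
\[
|S''(A)[B,B']|\le C\alpha\|B\|_*\|B'\|_* .
\]
\end{lemma}

\begin{proof}
The variation of $\int\tr h_-$ under a change $H'$ of $H$ is $\int\tr(H'Q)$. Put $X=D_A-\beta m$ and $H_y=\beta m+\ri eA_0+yX$, $0\le y\le1$. These operators satisfy \eqref{eq:krein} with a mass term $\ge m$. Let $Q_y$ be the corresponding projections. Then
\[
S(A)=-2m|\LL|\tau+\int_0^1\rd y\int_0^\tau\rd t\sum_x\varsigma_y(x,t),\qquad\varsigma_y(x,t)=\tr_{\cz^4}(XQ_y)(x,x).
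\]
Since $\alpha_5X\alpha_5=-X$ and $\tr X=0$, \eqref{eq:five} shows that $S$ is real. The antiunitary time reversal maps $H$ to the operator with field $-A$, so $S$ is even.

Each $\varsigma_y(x,t)$ is invariant under the gauge transformations $A_0\mapsto A_0+\dot\chi$, $A_j\mapsto A_j+\partial_j\chi$. Its second derivative is bounded by $C\alpha$ times a product of exponentially weighted averages of $|B|$ and $|B'|$ around $(x,t)$. In this bound we may replace $B$ and $B'$ by gauge equivalent fields.

Choose $t_0\in[t,t+1]$ at which the weighted spatial norms of $B$ and $\mathsf F_B$ do not exceed twice their time averages. Within distance $L/4$ of $(x,t)$, choose the gauge with $B_0=0$ which is axial about $x$ at the time $t_0$. There the new $B$ is a sum of plaquette values at $t_0$ and of time integrals of the electric components of $\mathsf F_B$. The number of terms and the lengths of the integrals are polynomial in the distance. The region beyond $L/4$, where the gauge function is cut off, carries a weight $e^{-cL}$. Do the same for $B'$, sum over $x$, and integrate over $t$.
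\end{proof}

Let $\EE$ be the expectation in the probability measure proportional to $e^{-S}\rd\EE_0$. It is invariant under space-time translations, cubic rotations, and $A\mapsto-A$. By Lemma~\ref{l:action} and \eqref{eq:sob}, $S''[B,B]\ge-\frac12\cm B^2$ for small $\alpha$. The Bakry-\'Emery criterion \cite{BE,FU} then gives the logarithmic Sobolev inequality $\mathrm{Ent}\,e^G\le\EE(\cm{\nabla G}^2e^G)$. We use three standard consequences:
\begin{gather}
\mathrm{Var}\,G\le2\,\EE\cm{\nabla G}^2,\qquad\log\EE e^{G-\EE G}\le\sup\cm{\nabla G}^2,\label{eq:conc}\\
\log\EE e^G\le2\,\EE G\qquad\text{if }G\ge0\text{ and }\cm{\nabla G}^2\le G/2.\label{eq:self}
\end{gather}
The last one is due to Bobkov and G\"otze \cite{BG}. It follows by integrating $y\phi'-\phi\le y^2\phi'/2$ for $\phi(y)=\log\EE e^{yG}$.

For each $\alpha$ and $L$ we let $\tau\to\infty$ along a sequence for which the covariance of $A$ converges.

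\subsection{The mass shift}\label{sec:mass}
Write $h_+=E+eh_1+e^2h_2+\dots$. For small $k>0$ choose smooth radial multipliers $0\le\pi_1,\pi_2\le1$ as follows. The multiplier $\pi_2$ equals one for $|p|\le k$ and vanishes for $|p|\ge2k$. The multiplier $\pi_1$ equals one for $|p|\le ck$ and is supported where $E-m\le\frac12\min_{|p|\ge k}(E-m)$. With $\pi'=1-\pi_2$, put
\[
Y(t)=\int_0^\infty\Big(e^{sE}\pi_1h_1(t+s)\pi'e^{-sE}-e^{-sE}\pi'h_1(t-s)\pi_1e^{sE}\Big)\rd s .
\]
This is linear in $A$. Both $Y$ and $\dot Y$ are $O([A])$, with constants polynomial in $1/k$. Moreover $\dot Y+[E,Y]=-\pi_1h_1\pi'-\pi'h_1\pi_1$. For $K=1+eY$ we thus have, as a power series,
\[
\tilde h:=K^{-1}(h_+K+\dot K)=E+e\tilde h_1+e^2\tilde h_2+\dots
\]
with
\begin{equation}\label{eq:h1}
\tilde h_1=(1-\pi_1)h_1(1-\pi_1)+\pi_1h_1\pi_2+\pi_2h_1\pi_1-\pi_1h_1\pi_1 .
\end{equation}
For a translation covariant random operator $X$ put $\langle X\rangle=\EE\sum_yX(x,y)$. This is its mean matrix element between constant spinors. In our applications it is a scalar by cubic symmetry. We set $\delta(k)=\re\langle\tilde h_2\rangle$.

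The same number governs the propagation of a slow electron. Let $P^C=e^{-\ri eA_0}Pe^{\ri eA_0}$ and, for $T\ge1$,
\begin{equation}\label{eq:k}
\gk=e^{Tm}\,\iota^*F^*P^C(T)\,\cU_0^C(T,0)\,P^C(0)F\iota,\qquad c(T)=\langle\gk_2\rangle .
\end{equation}

\begin{lemma}[\textbf{Mass shift}]\label{l:mass}
There is a real number $\delta=\delta(\alpha,L)$ with $|\delta|\le C$ and $|\delta(k)-\delta|\le Ck^{1/2}$. Moreover, $\re c(T)/T\to-\delta$ as $T\to\infty$, uniformly in $\alpha$ and $L$.
\end{lemma}

\begin{proof}
As a power series, $\gk$ is the propagator of $\tilde h-m$ multiplied on each side by a factor which does not grow with $T$. To order zero these factors are $s^{\pm1}$, and $s=1$ at $p=0$. Hence $c(T)$ is the sum of $-T\langle\tilde h_2\rangle$, of
\begin{equation}\label{eq:double}
\iint_{0<s<t<T}\big\langle\tilde h_1(t)e^{-(t-s)(E-m)}\tilde h_1(s)\big\rangle\,\rd s\,\rd t,
\end{equation}
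and of terms containing a boundary factor and at most one time integral of $\tilde h_1$.

By \eqref{eq:conc} the spectral density of $A$ at frequency $\omega$ and momentum $q$ is at most $Cq^{-2}(1+\omega^2)^{-1}$. So a single time integral has variance at most $C_kT$, and the boundary terms are bounded by $C_k\sqrt T$. By \eqref{eq:h1} only $|q|\le2k$ contributes to \eqref{eq:double}, which is therefore bounded by
\[
CT\int_{|q|\le2k}\rd q\int\frac{\rd\omega}{q^2(1+\omega^2)(|\omega|+q^2)}\le CTk^{1/2}.
\]
Thus $|\re c(T)/T+\delta(k)|\le Ck^{1/2}+C_kT^{-1/2}$ for all $k$ and $T$. The assertions follow.
\end{proof}

Next we construct a norm in which the electrons decay at the shifted rate. Put $\ell=\log(1/\alpha)$ and $k=\ell^{-10}$. The symbol $\lesssim$ means $\le C\ell^C$. Let $\tilde A$ be $A$ with each component clipped at $\pm\ell$, and from now on let $K=1+eY[\tilde A]$. Then $\|K-1\|+\|\dot K\|\lesssim e$.

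Let $\theta^2+\theta'^2=1$ be a smooth partition with $\theta=1$ for $|x|\le\alpha^{-2}$ and $\theta=0$ for $|x|\ge2\alpha^{-2}$. Put
\[
\cB=\theta(KK^*)^{-1}\theta+\theta'^2,\qquad\cH(g)=\cB^{-1/2}\big(\re(\cB g)-\tfrac12\dot\cB\big)\cB^{-1/2}.
\]
So $\cH(g)$ is the Hermitian part of the generator $g$ with respect to the norm $(u,\cB u)^{1/2}$. For $0\le\gamma\le1$ on two-spinors put
\begin{equation}\label{eq:gammas}
\hat\gamma=\cB^{-1/2}\gamma\cB^{-1/2},\qquad\gamma_1=K^{-1}\theta\hat\gamma\theta(K^{-1})^*,\qquad\gamma_2=\theta'\hat\gamma\theta'.
\end{equation}
Then $0\le\gamma_1\le1$ and $\tr\gamma_1+\tr\gamma_2=\tr\gamma$.

\begin{proposition}[\textbf{Decay rate of the electrons}]\label{p:rate}
There is a process $\Upsilon(t)\ge0$ with
\begin{equation}\label{eq:ups}
\EE\Upsilon^2\le\alpha^{10},\qquad\cm{\nabla\textstyle\int_0^\tau\Upsilon^2}^2\lesssim\int_0^\tau\Upsilon^2,
\end{equation}
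such that the following holds for all $A$ and $t$.
\begin{enumerate}
\item $\cH(h_+)\ge\re h_+-o(1)-X$, where the trace norm satisfies $\|X\|_1\lesssim\alpha\Upsilon^2$.
\item With $n=\tr\gamma$ and $\sT=\tr\gamma_1p^2$,
\begin{multline*}
\tr\gamma\cH(h_+)\ge\tr\gamma_1(E+\alpha\delta)+m\tr\gamma_2-o(1)\big(\tr\gamma_1|p|^{7/2}+\alpha^{1/3}\sT+\alpha n\big)\\
-C\ell^C\big(e(\sT+\alpha n)^{1/2}\|\rho_{\gamma_1}\|_{3/2}^{1/2}+\alpha^2n\big)\Upsilon .
\end{multline*}
\end{enumerate}
The bounds \eqref{eq:ups} remain true if the center of $\theta$ is moved in a piecewise constant way.
\end{proposition}

\begin{proof}
Let $\vartheta(x)=\langle\alpha^2x\rangle^{-4}$. We put
\[
\Upsilon^2=\|\vartheta\,(|\partial A_0|-\ell/2)_+\|_2^2+\sum_d\|\vartheta d\|_6^2,
\]
where $d$ runs over $O(\ell)$ functions introduced below. Each $d$ is a local average of the excess of a random variable over a threshold. By \eqref{eq:conc} this threshold is exceeded with probability at most $Ce^{-c\ell^2}$. Also, $d$ is a Lipschitz function of $A$ in $L^2_t\ell^6_x$, with constant $\lesssim1$. Together with \eqref{eq:sob} this gives \eqref{eq:ups}.

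The operator $\theta\hat\gamma\theta$ is supported in $|x|\le2\alpha^{-2}$. So if $\rho'$ is the density of $\gamma_1$, or of $\gamma_1$ conjugated by any of the multipliers used below, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\sum_x\rho'd^2\lesssim\|\rho_{\gamma_1}\|_{3/2}\Upsilon^2 .
\end{equation}

(1) We have $\re(\cB h_+)=\re h_++\re((\cB-1)h_+)$. The term $\ri eA_0$ in $h_+$ enters the second summand only through $[\cB,A_0]$. By Lemma~\ref{l:split}(3), this summand is $O(e+\alpha[\partial A_0])$ up to powers of $\ell$, and it is localized to $|x|\le2\alpha^{-2}$. Now use $|\partial A_0|\le\ell+(|\partial A_0|-\ell/2)_+^2$.

(2) \emph{Localization.} The first of our functions is $d_0=[A-\tilde A]$. Commuting $h_+$ with $\theta$ and $\theta'$ costs $\lesssim\alpha^2n(1+\Upsilon)$. Up to this error,
\[
\tr\gamma\cH(h_+)=\tr\gamma_1\re\tilde h+\tr\gamma_2\re h_+ ,
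\]
and the last term is at least $m\tr\gamma_2$.

\emph{Large fields.} Let $R=h_+(A)-h_+(\tilde A)=O(ed_0)$. Then $K^{-1}RK-R=O(\alpha d_0)$, up to powers of $\ell$. By Lemma~\ref{l:split}(2),
\[
\re R\ge2\re\sZ(\tilde A)^*\big(\sZ(A)-\sZ(\tilde A)\big),\qquad\sZ(\tilde A)=\sZ_0+O(e\ell),\qquad\sZ_0^*\sZ_0=E-m\le Cp^2.
\]
By the Schwarz inequality and \eqref{eq:holder}, replacing $h_+(A)$ by $h_+(\tilde A)$ costs at most the last term in (2). Afterwards $\tilde h=E+e\tilde h_1+\alpha\tilde h_2$, with field $\tilde A$, up to an operator of norm $\lesssim e^3$.

\emph{First order.} The first term of \eqref{eq:h1} contributes
\[
\lesssim e\tr\gamma_1(1-\pi_1)^2=o(1)\tr\gamma_1|p|^{7/2}.
\]
In the other terms we use $\re h_1=2\re\sZ_0^*\sZ_1$. We replace $\tilde A$ by $A$ in $\sZ_1$, at the same cost as before. By Lemma~\ref{l:split}(2), $\sZ_1$ depends only on the $A_j$ and on $\partial A_0$.

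Decompose the momenta on both sides of $\sZ_0^*\sZ_1$ into smooth dyadic shells of sizes $q$ with $q_0\le q\le Ck$. Here $q_0=\alpha^{1/5}$, and the lowest shell is a ball. Collect the terms in which the larger shell has size $q$. In these we may replace $(A_j,\partial A_0)$ by its convolution $G_q$ with a low-pass filter at momentum $Cq$.

This filter has $\ell^{3/2}$ norm at most $Cq$. By \eqref{eq:sob}, $G_q(x,t)$ is a centered linear functional with Lipschitz constant $Cq$. Put $d_q=[(|G_q|-q\ell)_+]$, so that $\sZ_1=O(q\ell+d_q)$. The part with $d_q$ is again bounded by means of \eqref{eq:holder}.

For $q>q_0$, the shell $q$ contains at most $Cq^{-7/2}\tr\gamma_1|p|^{7/2}$ particles. The part with $q\ell$ thus contributes at most
\[
Ce\,q\cdot q\ell\cdot\big(q^{-7/2}\tr\gamma_1|p|^{7/2}\big)^{1/2}n^{1/2}\le C\ell q^{1/4}\big(\tr\gamma_1|p|^{7/2}+\alpha n\big).
\]
The sum of $\ell q^{1/4}$ over the shells is $o(1)$. The lowest shell contributes
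\[
Ceq_0\ell(\sT n)^{1/2}=o(1)(\alpha^{1/3}\sT+\alpha n).
\]

\emph{Second order.} Let $\gw(x)=\sum_y\tilde h_2(x,y)$, and let $\bar\gw$ be its average over a ball of radius $r=\alpha^{-1/10}$. Summation by parts gives
\[
\alpha|\tr\gamma_1(\tilde h_2-\bar\gw)|\lesssim\alpha r(\sT n)^{1/2}=o(1)(\alpha^{1/3}\sT+\alpha n).
\]
By \eqref{eq:sob}, $\bar\gw(x,t)$ has Lipschitz constant $\lesssim r^{-1/2}$. By Lemma~\ref{l:mass}, $\re\EE\bar\gw=\delta+o(1)$, since the clipping changes the mean by $\lesssim e^{-c\ell^2}$. Our last function is $d=[(|\bar\gw-\EE\bar\gw|-\ell^{-1})_+]$. Its contribution is
\[
\alpha\sum\rho_{\gamma_1}d\le e(\alpha n)^{1/2}\Big(\sum\rho_{\gamma_1}d^2\Big)^{1/2},
\]
and \eqref{eq:holder} completes the proof.
\end{proof}

\section{Spectral shift from Schr\"odinger to Dirac operators}\label{sec:shift}

In this section we work on the infinite lattice. For small $a$,
\begin{equation}\label{eq:gap}
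D-y\kappa v\ \text{ is invertible for all }y\in[0,1];
\end{equation}
see Appendix~\ref{app}. We assume this from now on.

\subsection{The static problem}
\begin{lemma}[\textbf{Block diagonalization}]\label{l:W}
There is a unitary $W=1+O(\jx^{-2})$ such that
\[
W^*F^*(D-\kappa v)FW=\diag(E-\kappa v+\Delta_+,\,-E-\kappa v+\Delta_-),\qquad\Delta_\pm=O(\jx^{-2}).
\]
The first block is $\ge c$ and the second is $\le-c$. For each $R\ge1$ there is a unitary $W_R$ such that $W_R-1$ is supported in $|x|\le R$ and, uniformly in $R$,
\[
W-W_R=O(R^{-1/4}\jx^{-7/4}).
\]
\end{lemma}

\begin{proof}
We have $F^*vF=v+O(\jx^{-2})$. Let $\Gamma_y$ be the negative spectral projection of $F^*(D-y\kappa v)F$, and let $G(z)$ be the resolvent of this operator. Its kernel decays exponentially. In the contour integral for $\partial_y\Gamma_y$ write $GvG=[G,v]G+vG^2$. The second term integrates to zero. Hence $\partial_y\Gamma_y=O(\jx^{-2})$. Let $W=W(1)$, where $W(y)$ solves Kato's equation $W'=[\partial_y\Gamma_y,\Gamma_y]W$ with $W(0)=1$. For $W_R$, restrict the generator to $|x|\le R$.
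\end{proof}

Put
\[
h=E-m-\kappa v+\Delta_+,\qquad w_a=|p|^{7/2}+\jx^{-7/4},
\]
so that $\lambda_n(h)=\lambda_n^{a,\Lambda}$. Let $\cD$ be $\cD_L$ with $v$ in place of $v_L$, and let
\[
\cF_Z=\alpha^2\big(E_\TF(Z)+(\tfrac12-s_{a,\Lambda}(\kappa))Z^2\big).
\]

\begin{proposition}[\textbf{Mean-field energy}]\label{p:mf}
The series $s_{a,\Lambda}(\kappa)$ converges absolutely. Moreover:
\begin{enumerate}
\item Let $C_1>0$, let $\eta>0$ be small, and put $h'=h-\eta w_a-\eta\alpha^{1/3}p^2$. There are $\mu\in[C_1\alpha,C\alpha^{2/3}]$ and $0\le\rho_0\le2$ with $\sum\rho_0\le Z$ and $\sum\rho_0^{5/3}\le C\alpha^{-1/3}$ such that, with $U=\alpha v*\rho_0$,
\[
-\tr(h'+U+\mu)_--\mu Z-\alpha\cD(\rho_0)\ge\cF_Z-C\eta-o(1).
\]
\item There is a finitely supported projection $\Pi$ of rank $Z$ with
\[
\tr\Pi p^2\le C\alpha^{-1/3},\qquad\tr\Pi w_a\le C,\qquad\tr\Pi h+\alpha\cD(\rho_\Pi)\le\cF_Z+o(1).
\]
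\end{enumerate}
\end{proposition}

We shall often use two consequences of the Lieb-Thirring and H\"older inequalities. If $0\le\gamma\le1$, $\tr\gamma\le CZ$, and $\sT=\tr\gamma p^2$, then
\begin{equation}\label{eq:LT}
\|\rho_\gamma\|_{3/2}\le C(\tr\gamma)^{1/6}\sT^{1/2},\qquad\tr\gamma h'\ge c\sT-C\alpha^{-1/3}.
\end{equation}
For the densities $\rho_0$ and $\rho_\Pi$ of the proposition, and the potentials $U$ they generate, one finds
\begin{equation}\label{eq:U}
\|U\|_\infty\le C\alpha^{2/3},\qquad\|\partial U\|_2^2\le C\alpha^2\cD(\rho)\le C\alpha^{2/3}.
\end{equation}

\subsection{Estimate on the spectral shift}
We pass to $L^2(\rz^3,\cz^2)$. Put
\[
w=\min\{|p|^{7/2},p^2\}+|x|^{-1}\jx^{-3/4}.
\]
For $\epsilon\ge0$ and an operator $g$ let
\[
\cF_\epsilon[g]=\min\{\tr(g+\epsilon)\gamma+\alpha\cD_c(\rho_\gamma):0\le\gamma\le1,\ \tr\gamma\le Z\},
\]
where $\cD_c$ is the usual Coulomb energy. For the operators below a minimizer exists. With its Hartree potential $U$ and a multiplier $0\le\mu'\le C\alpha^{2/3}$, it lies between the projections $1(g+U+\epsilon+\mu'<0)$ and $1(g+U+\epsilon+\mu'\le0)$.

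Let $\cC$ be the class of operators $\gt(p)-V(x)$ with radial $\gt$ and $V$ such that, for some constants,
\[
cp^2\le\gt\le Cp^2,\qquad|\gt-p^2/2|\le C|p|^{7/2},\qquad|V-\kappa/|x||\le C|x|^{-1}\jx^{-3/4}.
\]

\begin{lemma}[\textbf{Radial comparison}]\label{l:radial}
For $g,g'\in\cC$, the differences $\cF_\epsilon[g]-\cF_\epsilon[g']$ and $\tr(g+\epsilon)_--\tr(g'+\epsilon)_-$ are bounded uniformly in $\alpha$ and $\epsilon>0$. Moreover, $\sum_n|\lambda_n(g)-\lambda_n(g')|<\infty$.
\end{lemma}

\begin{proof}
Two operators in $\cC$ have a common lower bound in $\cC$. So we may assume $g\le g'\le g+Cw$. It suffices to show $\tr\gamma w\le C$ for a rotation invariant minimizer $\gamma$ belonging to $g$. Let $\gamma_l$ be its part of angular momentum $l$.

The orbitals satisfy $(u,gu)\le0$. Comparison with hydrogen gives
\[
\tr\gamma_l(p^2+|x|^{-1})\le C(2l+1)\sum_{n\ge1}(n+l)^{-2}\le C .
\]
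Since $U$ is positive and superharmonic, $\re(p^2u,Uu)\ge0$. Testing the eigenvalue equation with $p^2u$ and using Hardy's inequality, we get
\[
\|p^2u\|\le C\||x|^{-1}u\|\le C(l+1)^{-1}\|pu\|.
\]
Hence $\tr\gamma_l(p^4+|x|^{-2})\le C(l+1)^{-2}$. By H\"older's inequality $\tr\gamma_lw\le C(l+1)^{-3/2}$, which is summable.

The same argument with $U=0$ bounds the difference of the traces. The last assertion follows by Fatou's lemma as $\epsilon\to0$.
\end{proof}

Identify lattice functions with functions whose Fourier transform is supported in the Brillouin zone. Extend $h$ by $p^2/2$ on the orthogonal complement. Multiplication by $v$ is the same on the lattice and in the continuum on functions with momenta $|p|\le2/a$, since $v$ is band-limited. Splitting smoothly at these momenta, one sees that the compression of $w_a$ is at most $Cw$ and that
\[
h-S_\kappa=\Delta_1(p)+\Delta_2 .
\]
Here $|\Delta_1|\le Cp^4$, $\Delta_1$ is supported in the zone, and $w^{-1/2}\Delta_2w^{-1/2}$ is compact. Indeed, $\Delta_2$ consists of $\Delta_+$, of $\kappa(|x|^{-1}-v)$, and of terms of size $\jx^{-1}$ which act only on momenta of order $1/a$ or larger.

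In particular, $\pm\Delta_2\le\eta w+C_\eta\jx^{-2}$ for every $\eta>0$. Put $h_y=S_\kappa+y(h-S_\kappa)$ for $0\le y\le1$. For some $\eta_0>0$, all $h_y$ and $h_y-\eta_0w$ lie between two fixed operators of $\cC$. By Lemma~\ref{l:radial} the series $s_{a,\Lambda}$ converges absolutely, and
\begin{equation}\label{eq:wbound}
\eta_0\tr\gamma w\le\cF_\epsilon[h_y]-\cF_\epsilon[h_y-\eta_0w]\le C
\end{equation}
for minimizers $\gamma$ of $\cF_\epsilon[h_y]$.

\begin{lemma}[\textbf{The interaction does not affect the shift}]\label{l:limit}
If $0\le\epsilon\le C\alpha$, then
\[
\cF_\epsilon[h]-\cF_\epsilon[S_\kappa]\to-\kappa^2s_{a,\Lambda}(\kappa)\qquad\text{as }\alpha\to0 .
\]
\end{lemma}

\begin{proof}
By concavity the difference equals $\int_0^1\tr\gamma_y(\Delta_1+\Delta_2)\rd y$, with minimizers $\gamma_y$. Since $\|U\|_\infty+\epsilon+\mu'\to0$, every weak limit point $\gamma$ of $\gamma_y$ lies between $1(h_y<0)$ and $1(h_y\le0)$.

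Zero modes for different $y$ are orthogonal with respect to the form $h-S_\kappa$. So this form vanishes on the kernel of $h_y$ for all but countably many $y$, and the ambiguity in $\gamma$ is irrelevant.

By \eqref{eq:wbound} and compactness, $\tr\gamma_y\Delta_2$ converges to $\tr\gamma\Delta_2$ along a convergent subsequence. Momenta $|p|\le q$ contribute at most $Cq^{1/2}$ to $\tr\gamma_y\Delta_1$. Let $1_q$ project onto the remaining momenta in the zone. Write $h_y=\gt(p)-\cV$. The orbitals satisfy
\[
1_qu=1_q(\gt+\lambda)^{-1}(\cV-U)u,\qquad0\le\lambda\le C .
\]
The squared norms of the terms with $U$ add up to at most $C_qZ\|U\|_\infty^2\to0$. The operator $1_q\cV w^{-1/2}$ is compact. By \eqref{eq:wbound}, up to an arbitrarily small error in the sum of squared norms, all $1_qu$ therefore lie in a fixed finite-dimensional space. Hence $\tr\gamma_y1_q\Delta_1$ converges as well.

By dominated convergence the limit of the difference is $\int_0^1\tr1(h_y<0)(h-S_\kappa)\rd y$. The same argument without interaction and without the constraint shows that this is also the limit of $\tr(S_\kappa+\epsilon)_--\tr(h+\epsilon)_-$ as $\epsilon\to0$. The latter is $-\kappa^2s_{a,\Lambda}$.
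\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:mf}]
We use two known facts about $S_\kappa$. The first is the non-relativistic Scott correction for the reduced Hartree-Fock energy,
\[
\cF_0[S_\kappa]=\alpha^2\big(E_\TF(Z)+Z^2/2\big)+o(1);
\]
see \cite{Hu,SW1,SW2} and \cite[Section 4]{FSW2}. The second is that $\alpha^{1/3}\cF_{y\alpha^{2/3}}[S_\kappa]$ converges to the Thomas-Fermi energy with chemical potential $y$, whose right derivative at $y=0$ is the neutral particle number $\kappa$ \cite{LS}. By concavity in $\epsilon$, these facts and Lemma~\ref{l:limit} give
\begin{equation}\label{eq:Feps}
\cF_\epsilon[h]-\epsilon Z=\cF_Z+o(1)\qquad\text{for }0\le\epsilon\le C_1\alpha .
\end{equation}

Let $\gamma$ be a lattice density matrix with $\tr\gamma\le Z$ and $\tr\gamma p^2\le C\alpha^{-1/3}$. On $|k|<\Lambda$, the Fourier transforms of its lattice and continuum densities differ by at most $Cn_>$, where $n_>=\tr\gamma1(|p|>2/a)$. Also $(1-f(k/\Lambda)^2)/k^2$ is bounded. Hence
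\begin{equation}\label{eq:DD}
\alpha|\cD-\cD_c|\le C\alpha\big(\|\rho_\gamma\|_2^2+n_>\cD_c^{1/2}+n_>^2\big)\le C\alpha^{2/3}+C\alpha^{1/3}\tr\gamma w .
\end{equation}

(1) Put $\epsilon=C_1\alpha$. Let $\rho_0$ be the density of a minimizer of $\tr(h'+\epsilon)\gamma+\alpha\cD(\rho_\gamma)$ on the lattice, subject to $\tr\gamma\le Z$. Let $\mu=\epsilon+\mu'$, with $\mu'$ the multiplier. The bounds on $\rho_0$ and $\mu$ follow from \eqref{eq:LT} and comparison with hydrogen. The left side in (1) equals the minimum less $\epsilon Z$.

By \eqref{eq:DD} the minimum is at least $\cF_\epsilon[h-C\eta w-\eta\alpha^{1/3}p^2]-o(1)$. By concavity, \eqref{eq:wbound}, and $\cF_\epsilon[h-cp^2]\ge-C\alpha^{-1/3}$, this is at least $\cF_\epsilon[h]-C\eta-o(1)$. Now use \eqref{eq:Feps}.

(2) Compress a minimizer of $\cF_0[h]$ to the zone. This does not increase $\tr h\gamma$. By \eqref{eq:wbound} the part outside the zone has bounded kinetic energy and trace. So the compression changes $\alpha\cD_c$ by at most $C\|U\|_\infty Z^{1/2}+C\alpha^{1/3}=o(1)$. By \eqref{eq:DD} we may then replace $\cD_c$ by $\cD$.

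Approximate the result by a finitely supported matrix, and bring its trace to $Z$ by adding wide, distant wave packets. By Lieb's construction \cite{Li}, this matrix is an average of projections of rank $Z$ in which the occupations of its eigenvectors $u_j$ are non-positively correlated. The average energy exceeds that of the matrix by at most
\[
\alpha\sum_j\lambda_j\cD(|u_j|^2)\le C\alpha\sum_j\lambda_j\|pu_j\|\le C\alpha^{1/3},
\]
where $\lambda_j$ are the occupation numbers. By (1) with $\eta\to0$, no projection has energy below $\cF_Z-o(1)$. Markov's inequality therefore provides one with all three properties.
\end{proof}

\section{Proof of the Scott correction}\label{sec:proof}

Fix a small $\eta>0$ and put $R=\eta^{-4}$. Put $\cF_0=0$ and
\[
E_\eta=\tr\big[(W_R\Gamma_0W_R^*-\Gamma_0)F^*(D-\kappa v)F\big].
\]
This number approximates the polarization energy of the vacuum. Its value will not matter.

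\begin{proposition}[\textbf{Nucleus and atom}]\label{p:main}
For $N=0$ and for $N=Z$,
\[
\big|E_L(N,Z)-E_L(0,0)-\tfrac12\alpha Z^2v_L(0)-E_\eta-N(m+\alpha\delta)-\cF_N\big|\le C\eta+o(1).
\]
\end{proposition}

\begin{proposition}[\textbf{Free electron}]\label{p:one}
$E_L(1,0)-E_L(0,0)=m+\alpha\delta+o(\alpha)$.
\end{proposition}

In the proofs we transplant the static objects of Section~\ref{sec:shift} to the torus. On the fundamental cell $|v_L-v|\le C/L$ and $|\partial v_L-\partial v|\le C/L^2$. The resulting errors vanish as $L\to\infty$ at fixed $\alpha$, and we omit them. For $N=0$ we take $\rho_0=0$.

\subsection{Lower bound on the energy}
For $N=Z$ take $\rho_0$ and $\mu$ from Proposition~\ref{p:mf}(1), applied with $C\eta$ in place of $\eta$ and with a large constant $C_1$.

\emph{Step 1: A frame adapted to the nucleus.} The factor $s$ in $\Phi$ is not unitary, and we remove it near the nucleus. Let $\theta_R$ be smooth, zero for $|x|\le R$, and one for $|x|\ge2R$. Put
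\[
b=1+\theta_R(s-1)\theta_R,\qquad\Sigma=s^{-1}W_Rb .
\]
Then $\Sigma-1$ decays exponentially outside $|x|\le2R$. Define $G(t)$ by
\[
(\Phi\Sigma)^{-1}(\partial_t+H-V)\Phi\Sigma=\partial_t+G .
\]
With $\cV_\pm=-\kappa v+\Delta_\pm+U$ we claim that
\begin{equation}\label{eq:G}
G=\diag(h_++\cV_+,\,h_-+\cV_-)+X_1+X_2+X_3,
\end{equation}
where
\[
X_1=O(\eta\jx^{-7/4}+[\partial U]),\qquad\|X_2\|_1\le C_\eta e[A](0,t),
\]
and $X_3$ is static and antisymmetric with $\|X_3\|_1\le C_\eta$.

For $A=0$ and $U=0$ we have $G=b^{-1}W_R^*F^*(D-\kappa v)FW_Rb$. Lemma~\ref{l:W} applies to the middle factor. Conjugation by $b$ changes the potentials by $O(\jx^{-2})$ on $|x|\ge R$. It changes $E$ by an antisymmetric operator and by $\frac12b^{-1}[b,[b,E]]b^{-1}=O(R^{-2})$, both localized near $R\le|x|\le2R$. This gives \eqref{eq:G} in that case.

The potential $U$ adds $U+O([\partial U])$. The field adds $\diag(h_+-E,h_-+E)$, its commutator with $\Sigma$, and the variation of $\Phi^{-1}[\kappa v,\Phi]$. The commutator belongs to $X_2$. The variation is $O(\jx^{-2}\min\{1,e[A]\})$. It belongs to $X_2$ for $|x|\le R$ and to $X_1$ for $|x|>R$. This proves \eqref{eq:G}.

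We need the trace of the lower block more precisely. Put $G'=\diag(h_+,h_-)-\Phi^{-1}V\Phi$. Then
\[
\tr\Gamma_0G=\tr h_--\tr VQ+\tr\big[(\Sigma\Gamma_0\Sigma^{-1}-\Gamma_0)G'\big].
\]
By Lemma~\ref{l:split}(4), $\re\tr VQ=2\sum V=0$. The last trace is localized and equals $E_\eta$ when $A=0$ and $U=0$. Thus
\begin{equation}\label{eq:lower}
\re\tr\Gamma_0G\ge\re\tr h_-+E_\eta-C_\eta e[A](0,t)-o(1).
\end{equation}

\emph{Step 2: Lyapunov exponents.} Let $\cG(t)$ be the Hermitian part of $G$ with respect to the periodic norm $\diag(\cB,1)$, defined in the same way as $\cH$. The growth rate of a volume element is bounded by the corresponding sum of eigenvalues of the Hermitian part. Hence
\begin{equation}\label{eq:lyap}
|\tr_N\wedge\,\cU_V(\tau,0)|\le C_L\exp\Big(-\int_0^\tau\min_\Gamma\tr\Gamma\cG\,\rd t\Big),
\end{equation}
where $\Gamma$ runs over the projections of rank $2|\LL|+N$. We have $\tr\Gamma_0\cG=\re\tr\Gamma_0G$. Write
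\[
\Gamma-\Gamma_0=\begin{pmatrix}\gamma&\omega\\ \omega^*&-\gamma'\end{pmatrix},\qquad n'=\tr\gamma',\qquad\tr\gamma=N+n',\qquad\|\omega\|_2^2\le n'.
\]
We shall show that
\begin{equation}\label{eq:goal}
\tr(\Gamma-\Gamma_0)\cG\ge N(m+\alpha\delta)+\cF_N+\alpha\cD(\rho_0)-C\eta-o(1)-\mathfrak e(t),
\end{equation}
with $\mathfrak e=C_\eta e[A](0,t)^2+C\alpha^{1/7}\Upsilon^2$.

\emph{Step 3: Pairs cost energy.} The operator $X_2$ contributes at most $\mathfrak e+o(1)$. The operator $X_3$ contributes $o(1)$, since $\|\cB-1\|=o(1)$. The Hilbert-Schmidt norm of $X_1$ is at most $C\eta+o(1)$ by \eqref{eq:U}. So the off-diagonal blocks contribute at most $(C\eta+o(1))(1+n')$.

Next we localize $\pm(\re h_\pm+\cV_\pm)$ to the inside and the outside of a large fixed ball. Outside, $\pm\re h_\pm\ge m$ and $\cV_\pm$ is small. Inside, $\pm\re h_\pm=E+O(e[A])$, and the gap of Lemma~\ref{l:W} applies. Together with Proposition~\ref{p:rate}(1), this shows that the upper block of $\cG$ is $\ge c$ and that the lower block is $\le-c$, up to operators of trace norm $\mathfrak e+o(1)$. Therefore
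\[
\tr(\Gamma-\Gamma_0)\cG\ge c(\tr\gamma+n')-C\eta-o(1)-\mathfrak e .
\]
This proves \eqref{eq:goal} for $N=0$. It also proves it for $N=Z$ if $n'\ge C'Z$ with a large constant $C'$.

\emph{Step 4: The electrons.} It remains to treat $N=Z$ and $\tr\gamma\le CZ$. We keep the lower bound $cn'$ for the positrons. For the upper block we use \eqref{eq:gammas} and Proposition~\ref{p:rate}(2).

Commuting $\cV_+$ with $K$ and $\theta$ gives errors of the type of $X_1$. Hence $\cV_+$ contributes $\tr(\gamma_1+\gamma_2)\cV_+$, up to
\[
C\sum_x\rho_{\hat\gamma}\big(\eta\jx^{-7/4}+[\partial U]\big).
\]
The part of this sum belonging to $\gamma_1$ is at most $C\eta\tr\gamma_1w_a+C\alpha^{1/3}\sT^{1/2}$. Here we used \eqref{eq:U} and $\sum\rho_{\gamma_1}^2\le C\sT$. The second term is $o(1)(\alpha^{1/3}\sT+1)$.

For the part belonging to $\gamma_2$, note that $C[\partial U]\le U+C''\alpha$. This follows from $|\partial v|\le C\jx^{-2}$, $v\ge c\jx^{-1}$, and $\rho_0\le2$. Also $\kappa v\le\alpha^2$ on the support of $\theta'$. So each particle of $\gamma_2$ has energy at least $m-C\alpha\ge m+\alpha\delta-\mu$, if $C_1$ is large.

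Since $\alpha\tr\gamma\le C$, the upper block contributes at least
\begin{equation}\label{eq:upperblock}
(m+\alpha\delta)(Z+n')+\tr\gamma_1(h'+U+\mu)-\mu(Z+n')-o(1)-\mathfrak e-\mathfrak r,
\end{equation}
where, by \eqref{eq:LT},
\[
\mathfrak r\lesssim\big(e(\sT+1)^{1/2}Z^{1/12}\sT^{1/4}+\alpha\big)\Upsilon .
\]
The term $\mu n'$ is absorbed by the positrons.

Suppose that $\sT\le C_2\alpha^{-1/3}$. Then $\mathfrak r\lesssim\alpha^{1/6}\Upsilon$, so $\mathfrak r\le\alpha^{1/7}(1+\Upsilon^2)$. Proposition~\ref{p:mf}(1) gives \eqref{eq:goal}.

Suppose that $\sT>C_2\alpha^{-1/3}$. Since $\sT\le CZ$, we have $\mathfrak r\le c\sT/2+\alpha^{1/7}\Upsilon^2+o(1)$, with $c$ from \eqref{eq:LT}. The quantities $\mu Z$, $|\cF_Z|$, and $\alpha\cD(\rho_0)$ are at most $C\alpha^{-1/3}$. So for large $C_2$, \eqref{eq:goal} follows from \eqref{eq:upperblock}, \eqref{eq:LT}, and $U\ge0$.

\emph{Step 5: Taking the expectation.} We insert \eqref{eq:lower}, \eqref{eq:lyap}, and \eqref{eq:goal} into \eqref{eq:FK}, and bound the phase by one. The term $\re\tr h_-$ produces exactly the weight $e^{-S}$. By \eqref{eq:sectors}, division by $\tr_0e^{-\tau H_0}$ normalizes this weight.

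What is left is $\EE\exp(C\int_0^\tau\mathfrak e)$. By \eqref{eq:sob} and \eqref{eq:ups}, the hypothesis of \eqref{eq:self} holds for small $\alpha$. So this expectation is at most $\exp(2C\tau\EE\mathfrak e)=e^{o(1)\tau}$. The term $\alpha\cD(\rho_0)$ cancels against the one in $C_0$. Letting $\tau\to\infty$ proves the lower bound in Proposition~\ref{p:main}. \qed

\subsection{Upper bound on the energy}
For $N=Z$ take $\Pi=\sum_j|u_j\rangle\langle u_j|$ from Proposition~\ref{p:mf}(2) and $\rho_0=\rho_\Pi$. For $N=0$ take $\Pi=0$. Put $f_j=F\iota u_j$ and $W'=FW_RF^*$. Let $\Psi$ be the operator which creates $f_1,\dots,f_N$ and then applies $\wedge W'$. Since $\|\Psi\|\le1$,
\begin{equation}\label{eq:corr}
\limsup_{\tau\to\infty}\frac{|\tr_0(e^{-(\tau-T)H_0}\Psi^*e^{-TH_Z}\Psi)|}{\tr_0e^{-\tau H_0}}\le e^{-T(E_L(N,Z)-E_L(0,0))}.
\end{equation}
We evaluate the left side for fixed $T$. Until the last step, constants may depend on $T$ and $\eta$. The symbol $[B](x)$ now stands for $[B](x,0)+[B](x,T)+\int_0^T[B](x,t)\rd t$.

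\emph{Step 1: Reduction to a determinant.} Use \eqref{eq:FK} with $V$ and $\rho_0$ switched on during $[0,T]$ only. Let $\Phi^C=e^{-\ri eA_0}\Phi e^{\ri eA_0}$. In the sector $0$, the evolution over $[T,\tau]$ is of rank one up to a relative error $C_Le^{-2m(\tau-T)}$. Its range is the exterior product of the columns of $\Phi_-^C(0)$. Hence the quotient in \eqref{eq:corr} equals, up to an error vanishing as $\tau\to\infty$,
\[
e^{-TC_0}\Big|\EE\Big[e^{\ri\Theta_0}\frac{\det\cK}{\det\cU_-(T,0)}\Big]\Big|,\qquad\Theta_0=e\sum_x\rho_0\Big(A_0(T)-A_0(0)+\int_0^TA_0\,\rd t\Big).
\]
Here $\cK=J\,W'^*\cU_V^C(T,0)W'I$. The matrix $I$ has the columns $\Phi^C_-(0)$ and $P^C(0)f_j$, and $J$ has the rows $\hat\Phi^C_-(T)$ and $f_j^*P^C(T)$. The insertion of $P^C$ amounts to row and column operations.

Let $\cR$ be the propagator from $0$ to $T$ generated by the lower block $h_--\hat\Phi_-V\Phi_-$ of $G'$, multiplied by the gauge factors. Then
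\[
\frac{\det\cR}{\det\cU_-(T,0)}=e^{\ri\Theta_1},\qquad\ri\Theta_1=\int_0^T\tr VQ\,\rd t=\frac1{\ri e}S'(A)[V1_{[0,T]}].
\]
In the last expression $V1_{[0,T]}$ is a variation of $A_0$. So $\Theta_1$ is real and odd in $A$. By Lemma~\ref{l:action} its Lipschitz constant is at most $Ce$. Hence $\Theta_1\to0$ in probability.

Put $X(A)=\diag(\cR^{-1},e^{Tm})\cK$. It remains to study $\det X(A)$.

\emph{Step 2: The static part.} Let $\mathcal P=W'F(\Gamma_0+\iota\Pi\iota^*)F^*W'^*$. For $A=0$, the matrix $\cK$ is similar, by the bounded factor $s$, to the compression of $e^{-T(D-V)}$ to the range of $\mathcal P$. Thus $\|X(0)^{-1}\|\le C$.

By Jensen's inequality, the determinant of this compression is at least $\exp(-T\tr\mathcal P(D-V))$. Lemma~\ref{l:W}, Proposition~\ref{p:mf}(2), and \eqref{eq:U} now give
\begin{equation}\label{eq:static}
e^{-TmN}\det X(0)\ge\exp\big(-T(E_\eta+Nm+\cF_N+\alpha\cD(\rho_0)+C\eta+o(1))\big).
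\end{equation}
The constant in front of $\eta$ does not depend on $T$ or $\eta$.

\emph{Step 3: The fluctuation.} Put $g=\jx^{-2}+[\partial U]$, and let $\rho$ be a local average of $\rho_0$. By Proposition~\ref{p:mf}(2) and \eqref{eq:U},
\begin{equation}\label{eq:sums}
\begin{gathered}
\sum g^2+\sum\rho(g^2+V^2)\le C,\qquad\sum\rho(g+|V|)\le C\alpha^{-1/3},\\
\|\rho\|_{3/2}\le C\alpha^{-1/3},\qquad\|\rho\|_{6/5}\le C\alpha^{-2/3}.
\end{gathered}
\end{equation}

In the frame $\Phi$, the off-diagonal blocks of $V$ are $O(g)$, and $W'-1=O(g^2)$. By the Dyson series, the evolution in this frame has off-diagonal blocks $O(g)$, and its lower block is $\cR+O(g^2)$. Its upper block differs from the one with $V=0$ and $W'=1$ by $O(g+|V|)$. Each derivative in the direction $B$ adds a factor $e[B]$ to these bounds, uniformly in $A$.

It follows that $\|X(0)-1\|_2\le C$, and that $X'=X(A)-X(0)$ satisfies
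\begin{equation}\label{eq:Xp}
\|X'\|_2^2\le C\Omega,\qquad\Omega:=\alpha\sum_x(\rho+g^2)[A]^2 .
\end{equation}
Moreover, with $\gk$ from \eqref{eq:k},
\begin{equation}\label{eq:trX}
|\tr X'-\tr\Pi(\gk(A)-\gk(0))|\le Ce\sum_x\big(g^2+\rho(g+|V|)\big)[A].
\end{equation}
The right side has expectation $O(\alpha^{1/6})$ and is at most $C\Omega^{1/2}$.

We have $\EE\Omega\le C$. By \eqref{eq:sob}, $\cm{\nabla\Omega}^2\le C\alpha\|\rho+g^2\|_{3/2}\,\Omega=o(1)\Omega$. By \eqref{eq:self}, $\EE e^{y\Omega}$ is therefore bounded as $\alpha\to0$ for every $y$.

We claim that $\|X'\|_2\to0$ in probability. By the above bounds it suffices to consider $e\Pi\gk_1\Pi$. The part of $\Pi$ with $|p|>q$ has trace at most $Cq^{-7/2}$. Between momenta $|p|\le q$ only field modes of momentum at most $2q$ act, and these have variance at most $Cq$. So $\alpha\EE\|\Pi\gk_1\Pi\|_2^2\le C(q+\alpha q^{-7/2})$ for every $q$, which proves the claim.

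Put $\Xi=X(0)^{-1}X'$. Then
\[
\det X(A)=\det X(0)\,e^{\tr\Xi}\,{\det}_2(1+\Xi),\qquad|\tr\Xi-\tr X'|\le C\|X'\|_2 .
\]
The regularized determinant satisfies $|\det_2(1+\Xi)|\le e^{\|\Xi\|_2^2/2}$, and it tends to one as $\|\Xi\|_2\to0$ \cite[Chapter 9]{Si}.

\emph{Step 4: The trace.} Expand $\tr\Pi(\gk(A)-\gk(0))$ in $e$. The remainder after the first order is at most $C\Omega$. The remainder after the second order has expectation $O(Ne^3)=o(1)$.

In the first two orders we replace $\Pi(y,x)$ by its value on the diagonal at the point where the field acts. The error is controlled by $j$, a local average of the geometric mean of $\rho_0$ and the kinetic energy density of $\Pi$. By \eqref{eq:sums},
\[
\|j\|_1\le C\alpha^{-2/3},\qquad\|j\|_{6/5}\le C\alpha^{-1/3}.
\]

After this replacement, the coefficient of the field in the first order is the response of $\gk$ at $p=0$ to a spatially constant field. A constant $A_j$ has no first order effect, since it changes $D$ at $p=0$ by an off-diagonal matrix. A constant $A_0$ multiplies $\gk$ by $\exp(-\ri e(A_0(T)-A_0(0)+\int_0^TA_0))$. This term cancels $\ri\Theta_0$.

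Hence $e\tr\Pi\gk_1+\ri\Theta_0$ is a linear functional bounded by $Ce\sum j[A]$. By \eqref{eq:sob} its Lipschitz constant is at most $C\alpha^{1/6}$. By \eqref{eq:conc} it tends to zero and has bounded exponential moments.

In the second order we obtain $\alpha\sum_x\tr\Pi(x,x)\sum_y\gk_2(x,y)$, up to an error with expectation at most $C\alpha\|j\|_1=o(1)$. Its mean is $\alpha Nc(T)$. By \eqref{eq:conc} and \eqref{eq:sob} its variance is at most $C\alpha^2\|\rho\|_{6/5}^2=o(1)$.

Altogether,
\[
e^{\ri\Theta_0+\ri\Theta_1}\frac{\det X(A)}{\det X(0)}-e^{\alpha Nc(T)}
\]
tends to zero in probability and is bounded in $L^2$. So its expectation tends to zero. Since $\alpha Nc(T)$ is bounded, \eqref{eq:corr} and \eqref{eq:static} give
\[
E_L(N,Z)-E_L(0,0)\le\tfrac12\alpha Z^2v_L(0)+E_\eta+Nm+\cF_N-\alpha N\frac{\re c(T)}T+C\eta+o(1).
\]
Finally we choose $T$ large and use Lemma~\ref{l:mass}. This completes the proof of Proposition~\ref{p:main}. \qed

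\subsection{The mass of the electron}
\begin{proof}[Proof of Proposition~\ref{p:one}]
Use \eqref{eq:corr} without the nucleus, with $W'=1$ and $\rho_0=0$, and with $\Psi$ creating one electron of momentum zero. The left side is
\[
e^{-Tm}|\langle\gk\rangle|=e^{-Tm}|1+\alpha c(T)+O_T(e^3)|.
\]
With Lemma~\ref{l:mass} this gives the upper bound.

For the lower bound it suffices by \eqref{eq:sectors} to estimate $\EE\|\cU_+(\tau,0)\|$. We let the ball of Proposition~\ref{p:rate} follow the electron. Apply part (2) of that proposition to projections of rank one. Then $\|\rho_{\gamma_1}\|_{3/2}\le C$, and the errors containing $\sT$ or $|p|^{7/2}$ are absorbed by $E-m$. For a large constant $C_3$ we get
\[
\cH(h_++C_3\alpha\theta'^2)\ge m'-e\Upsilon^2,\qquad m'=m+\alpha\delta-o(\alpha).
\]

Cut space into cubes $\square$ of side about $\alpha^{-2}/10$, and time into intervals of length $t_0=c'\alpha^{-2}$. By \eqref{eq:speed} and the exponential decay of $\Phi$,
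\[
|\cU_+(t,s)(x,y)|\le Ce^{C|t-s|-c|x-y|}.
\]
Center $\theta$ at $\square$ and let $c'$ be small. By Duhamel's formula, the term $C_3\alpha\theta'^2$ then changes $\cU_+(t+t_0,t)1_\square$ by at most $e^{-2mt_0}$ in norm. It follows that
\[
\|1_{\square'}\,\cU_+(t+t_0,t)1_\square\|\le\varpi(\square,\square')\exp\Big(-m't_0+e\int_t^{t+t_0}\Upsilon_\square^2\Big).
\]
Here $\sum_{\square'}\varpi(\square,\square')\le C$, because distant cubes are controlled by the preceding kernel bound.

Insert a sum over cubes after each interval. For every sequence of cubes, \eqref{eq:self} and \eqref{eq:ups} bound the expectation of the product of the random factors by $e^{\alpha^{10}\tau}$. Hence
\[
\EE\|\cU_+(\tau,0)\|\le C_L\,C^{\tau/t_0}e^{-(m'-\alpha^{10})\tau}.
\]
Since $1/t_0=o(\alpha)$, the lower bound follows.
\end{proof}

\subsection{Finishing the proof}
Subtract the case $N=0$ of Proposition~\ref{p:main} from the case $N=Z$. The terms $E_L(0,0)$, $\frac12\alpha Z^2v_L(0)$, and $E_\eta$ cancel. By Proposition~\ref{p:one} and $Z\alpha=\kappa$, the term $Z(m+\alpha\delta)$ equals $Z$ physical masses up to $o(1)$. Thus
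\[
|\cE_L(Z)-\cF_Z|\le C\eta+o(1)
\]
for every small $\eta>0$. Since $\alpha^{-2}=Z^2/\kappa^2$, this is Theorem~\ref{t1}. \qed

\appendix
\section{The continuum limit}\label{app}

We prove \eqref{eq:gap} and Theorem~\ref{t2}. First fix $\Lambda$, and denote the continuum objects by $a=0$.

The symbol of $D$ converges locally uniformly to that of the Dirac operator, and $E(p)\ge c|p|$ uniformly in $a$. Lattice and continuum multiplication by $v$ agree on momenta $|p|\le2/a$. Hence $D-y\kappa v$ converges in the norm resolvent sense as $a\to0$, uniformly in $y\in[0,1]$. Since $0\le y\kappa v\le\kappa/|x|$, the limit has no spectrum in $(-1,\sqrt{1-\kappa^2})$ \cite{DES}. This gives \eqref{eq:gap}, and $\lambda_n^{a,\Lambda}\to\lambda_n^{0,\Lambda}$ for each $n$.

To pass to the limit in \eqref{eq:shift} we need a summable majorant. By the min-max principle of \cite{DES}, the number of $\lambda_n^{a,\Lambda}$ below $-\epsilon$ is the number of negative eigenvalues of
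\[
q_\epsilon=M_0-m+\epsilon-\kappa v+\sigma_p(M'+\kappa v)^{-1}\sigma_p,
\]
where $\sigma_p=\sum_j\sigma_j\sin(ap_j)/a$ and $M'=M_0+m-\epsilon$. Dropping $v$ from the inverse gives an upper bound. For a lower bound we use
\[
(\sigma_pu,(M'+\kappa v)^{-1}\sigma_pu)\ge2\re(z,\sigma_pu)-(z,(M'+\kappa v)z)
\]
with $z=(\pi+\zeta(1-\pi))M'^{-1}\sigma_pu$. Here $\pi(p)$ is a smooth cutoff to a small ball, and $\zeta$ is a small constant. The part $z_1$ of $z$ containing $\pi$ satisfies $(z_1,vz_1)\le C\|p^2\pi u\|^2+C_\pi\|vu\|^2$, by integration by parts. The other part is absorbed because $\zeta^2\|v\|_\infty\ll\zeta$. Thus, uniformly for small $a\ge0$ and $\epsilon$,
\[
(1-C\epsilon)\gt_--\kappa v-Cv^2\le q_\epsilon-\epsilon\le(1+C\epsilon)\gt_+-\kappa v .
\]
The functions $\gt_\pm(p)=p^2/2+O(p^4)$ are radial and independent of $a$. They satisfy $c\min\{p^2,|p|\}\le\gt_\pm\le Cp^2$. Since $2\epsilon v\le\epsilon^2+v^2$, we can divide out the factors $1\pm C\epsilon$ at the cost of $C(\epsilon^2+v^2)$.

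Suppose now that $\gt\ge2\|V\|_\infty+1$ for $|p|>p_*$. By the Schwarz inequality, the number of negative eigenvalues of $\gt-V+\epsilon$ lies between those of the compressions of $\gt-V+\epsilon$ and of $\gt-V-V^2+\epsilon$ to $|p|\le p_*$. Therefore, at the cost of another multiple of $v^2$, we may replace the lattice by the continuum and $\gt_\pm$ by multiples of $p^2$ at large momenta.

We obtain operators $g_\pm\in\cC$, independent of $a$, such that for all large $n$
\[
\lambda_n(g_-)-C\lambda_n(g_-)^2\le\lambda_n^{a,\Lambda}\le\lambda_n(g_+)+C\lambda_n(g_+)^2 .
\]
Since $\lambda_n(g_\pm)=O(n^{-2/3})$, Lemma~\ref{l:radial} provides the majorant. Hence $s_{a,\Lambda}\to s_{0,\Lambda}$, and the latter series converges absolutely.

By Newton's theorem, $v$ increases to $1/|x|$ as $\Lambda\to\infty$. The forms $q_\epsilon$ with $a=0$ decrease accordingly on $C_c^\infty$. By \cite{DES}, $\lambda_n^{0,\Lambda}$ decreases to $\lambda_n^D$ for $\kappa<1$. The series $s^D$ converges absolutely by Sommerfeld's formula. Monotone convergence now gives $s_{0,\Lambda}\to s^D$. \qed

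\end{document}
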